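# The Ax-Sen-Tate theorem for p-adic Lie towers

Claude

*Autonomous unpublished manuscript*

## Introduction.

Let $K$ be a complete valued extension of $\mathbb Q_p$ and $L/K$ a finite Galois extension with group $H$. For $f\in L$ put $\delta(f):=\max_{h\in H}|hf-f|$. Ax [Ax] proved that
$$\operatorname{dist}(f,K)\le c\,\delta(f),\tag{0.1}$$
where $c$ depends only on $p$. Hence, for any algebraic extension $K_\infty/K$, the elements of the completion of $\bar K$ fixed by $\operatorname{Gal}(\bar K/K_\infty)$ are limits of elements of $K_\infty$. This is the Ax-Sen-Tate theorem ([T], [Se1], [Ax]). Tate's approach, by normalized traces, computes the higher Galois cohomology as well.

Now let $X$ be a smooth connected affinoid of dimension $d$ over a complete algebraically closed extension $C$ of $\mathbb Q_p$. Let $\tilde X\to X$ be a pro-étale torsor under a compact p-adic Lie group $G\subset GL_N(\mathbb Z_p)$. Denote by $G_n$ the congruence subgroups, and set $X_n:=\tilde X/G_n$, $A_n:=\mathcal O(X_n)$. The Galois invariants are now the sections of the completed structure sheaf, and one has an embedding
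$$B_0:=\Big(\bigcup A_n\Big)^{\wedge}\ \subset\ B:=\hat{\mathcal O}(\tilde X).\tag{0.2}$$
Is it an equality, and does (0.1) hold over all the $X_n$ with one constant? The density question, for general objects of the pro-étale site, was left open by Scholze in [S1] §4. Ax's proof picks a root of a derivative of the minimal polynomial of $f$, and such a choice cannot be made continuously over $X$.

The two rings coincide for affinoid perfectoid towers [S1]. The basic invariant of a general tower is its geometric Sen operator $\Theta$, an $N\times N$ matrix of 1-forms with coefficients in $B$. It was defined by Pan [P] and Rodríguez Camargo [RC] (see also [Hr]), following Faltings [F], and they use it to describe the locally analytic part of the cohomology of $\hat{\mathcal O}$. The relation between $\Theta$ having rank $d$ and the tower being perfectoid is studied in [BCH], [He], and [QY]. In this article the rank is arbitrary, and we deal with the whole Banach ring $B$.

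Let $r$ be the generic rank of $\Theta$. We assume that $X$ has a toric chart (see 1.1), as is always true locally.

**Theorem.** *(i) Every $r\times r$ minor $\mu$ of $\Theta$ (see 2.2) satisfies $\mu B\subset B_0$.*

*Suppose that $\Theta$ has rank $r$ at every point. Then:*

*(ii) One has $B_0=B$. There is a constant $c$ such that, for every $n$ and every finite étale Galois covering $Y\to X_n$, there is an $A_n$-linear retraction $\rho:\mathcal O(Y)\to A_n$ with $|f-\rho(f)|\le c\,\delta(f)$.*

*(iii) The ring $B$ is stably uniform. So $\operatorname{Spa}(B,B^\circ)$ is an adic space; its underlying space is $\varprojlim |X_n|$ and its structure sheaf is $\hat{\mathcal O}$.*

*(iv) Locally on $X$, the cohomology $H^\cdot(\tilde X,\hat{\mathcal O})$ is an exterior algebra over $B$ on $d-r$ generators of degree 1.*

The rank is constant off a nowhere dense Zariski closed subset. Thus *every p-adic Lie tower over a smooth rigid space is an adic space over a dense Zariski open subset, and satisfies the Ax-Sen-Tate theorem locally there*. By (iv), this space is not perfectoid when $r<d$.

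The hypothesis on the rank cannot be dropped: there is a $\mathbb Z_p$-tower over a curve with $B_0\ne B$ (see 3.6), so the density question has a negative answer in general. In that example the rank drops along a divisor. We do not decide whether $B_0=B$ when it drops only in codimension $\ge2$, and the positive results are limited to Lie groups.

Here is the plan of the proof. A covering of $X_n$ has two natural maps to $X_n$ on the level of functions: a trace weighted by an element provided by almost purity, which lands in a toric covering of $X_n$, followed by Tate's normalized trace $\tau$. The first is uniformly bounded. The second is not, because differential forms become divisible by $p$ in the tower.

We show that $\|\tau\|\le c|p|^{-rn}$. This comes from the *splitting theorem*: through a point where $\Theta$ has rank $r$ there passes a polydisc of volume about $|p|^{rn}$ over which $X_n$ splits. It is a geometric relative of Sen's comparison of the ramification and Lie filtrations [Se2].

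We then produce a bounded element $b$ with $p^{rn}\tau(b)$ close to a minor of $\Theta$. It represents a cup product of $r$ characters of $G_n$ and $d-r$ Kummer classes. Such a product lies in the top cohomology of $\mathbb Z_p^d$, so it is given by a single function. The maps $f\mapsto p^{rn}\tau(bf)$ are uniformly bounded, and the retractions are built from them. The use of a top-degree class to split a covering is in the spirit of Frobenius splitting [MR].

## 1. Normalized traces.

**1.1.** *Charts.* We normalize $|p|=1/p$ and fix an identification $\mathbb Z_p(1)=\mathbb Z_p$. Affinoids are smooth, of dimension $d$, and not necessarily connected. Functions carry the supremum norm, and cohomology is pro-étale. A Galois covering is a torsor under a finite group.

Let $S=(S_1,\dots,S_d):U\to\mathbb G_m^d$ be an étale map; set $d\log S:=d\log S_1\wedge\dots\wedge d\log S_d$. Adjoining the $p^k$-th roots of the $S_i$, we get coverings $U^{(k)}$. Their limit $U^{(\infty)}$ is a torsor under $\Gamma:=\mathbb Z_p^d$. Let $\gamma_i$ be the standard generators of $\Gamma$, and $\kappa_i\in H^1(U,\mathbb Z_p)$ the Kummer class of $S_i$. The *normalized trace*
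$$\tau=\tau_S:\bigcup_k\mathcal O(U^{(k)})\to\mathcal O(U)$$
is the average over $\Gamma$. The continuous cohomology of $\Gamma$ is computed by the Koszul complex of the $\gamma_i-1$. In particular, $H^d(\Gamma,\cdot)$ is the functor of coinvariants.

A *chart* is a map $T$ from $U$ to the unit torus which is a composite of rational embeddings and finite étale maps. It induces charts on finite étale coverings and on rational subdomains. For $U$ with a chart we use the following facts; see [S1] 4.5, 4.10, 4.12, 5.5, 5.6 and [S2] 3.23, 3.24.

(a) Any pro-finite étale covering $W$ of $U^{(\infty)}$ is affinoid perfectoid, and $\hat{\mathcal O}(W)$ is the completed union of the rings of finite level. For a $\mathbb Z_p$-local system $V$, the groups $H^{>0}(W,V\otimes\hat{\mathcal O}^+)$ are almost zero. So the cohomology of $U$ with coefficients in $\hat{\mathcal O}^+$ or $\hat{\mathcal O}^+/p^n$ is almost isomorphic to that of $\Gamma$ with coefficients in $\hat{\mathcal O}^+(U^{(\infty)})$, resp. its reduction modulo $p^n$.

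(b) (Almost purity.) Let $Y\to U$ be a Galois covering. For large $k$ there is $e\in\mathcal O(Y^{(k)})$ with $|e|\le p$ whose trace to $U^{(k)}$ is 1.

(c) The ring $\hat{\mathcal O}(U^{(\infty)})$ is topologically the completed direct sum of the $\mathcal O(U)T^\alpha$, $\alpha\in(\mathbb Z[1/p]\cap[0,1))^d$. Thus $\tau$ is continuous, and the Koszul complex of $\operatorname{Ker}\tau$ has a bounded contracting homotopy.

(d) There is an isomorphism of graded $\mathcal O(U)$-algebras
$$\mathrm{ht}:H^\cdot(U,\hat{\mathcal O})\xrightarrow{\sim}\Omega^\cdot(U).$$
It is independent of the chart, is compatible with étale pullback, and sends the Kummer class of a unit $u$ to $d\log u$.

**1.2.** For a single affinoid, (0.1) follows from Tate's argument.

**Lemma.** *If $U$ has a chart, then there is a constant $c_U$ such that every Galois covering $Y\to U$ admits an $\mathcal O(U)$-linear retraction $\rho$ with $|f-\rho(f)|\le c_U\,\delta(f)$.*

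*Proof.* Take $e$ as in 1.1(b) and set $f_1:=\operatorname{Tr}(ef)\in\mathcal O(U^{(k)})$. One has $f_1-f=\sum_h h(e)(hf-f)$, so $|f_1-f|\le p\,\delta(f)$. Since $\Gamma$ fixes $f$, this gives $|\gamma_if_1-f_1|\le p\,\delta(f)$. By 1.1(c), $|f_1-\tau f_1|$ is bounded by a fixed multiple of $\delta(f)$. Put $\rho(f):=\tau f_1$. ∎

The whole problem is the dependence of $c_U$ on $U$.

**1.3.** *The polydisc.* Let $P$ be the closed unit polydisc with coordinates $z_1,\dots,z_d$. It has the chart $(1+pz_i)$. The norm of a differential form on $P$ is the maximum of the norms of its coefficients. It does not depend on the choice of coordinates, and $|d\log u|\le1$ for every unit $u$. For an étale map $S:P\to\mathbb G_m^d$, the coefficient of $d\log S$ is a unit, so it has constant absolute value $|d\log S|$.

**Lemma.** *There is a constant $c$, depending only on $p$ and $d$, with the following properties.*

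*(i) If $\alpha\in H^i(P,\hat{\mathcal O}^+)$ vanishes in $H^i(P,\hat{\mathcal O}^+/p^n)$, $n\ge0$, then $|\mathrm{ht}(\alpha)|\le c|p|^n$.*

*(ii) For any étale $S:P\to\mathbb G_m^d$ and any function $b$ on one of the corresponding coverings $P^{(k)}$, one has*
$$|\tau_S(b)|\le c\,|b|\,|d\log S|^{-1}.\tag{1.3.1}$$

*Proof.* (i) The class $\alpha$ is divisible by $p^n$, so we can assume that $n=0$. By 1.1(a) for the chart $(1+pz_i)$, the class $p\alpha$ is represented by a Koszul cocycle of norm $\le1$. The coefficients of $\mathrm{ht}(p\alpha)$ are obtained by applying to it the normalized trace of that fixed chart, which is bounded.

(ii) We can assume that $|b|\le 1$. Then $b$ defines a class in $H^d(\Gamma,\mathcal O^+(P^{(k)}))$, hence a class $[b]\in H^d(P,\hat{\mathcal O}^+)$; we fix the sign by $[1]=\kappa_1\cdots\kappa_d$. After inverting $p$, the elements $b$ and $\tau_S(b)$ have the same image in the coinvariants. So
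$$\mathrm{ht}[b]=\tau_S(b)\,d\log S,\tag{1.3.2}$$
and we apply (i). ∎

## 2. The Sen operator.

**2.1.** Let $V$ be a $\mathbb Z_p$-local system of rank $N$ on a smooth rigid space. Its geometric Sen operator ([RC] §3) is a section $\Theta$ of $\mathcal End(V)\otimes\Omega^1\otimes\hat{\mathcal O}$, compatible with étale pullback. It has the following local description.

Suppose $U$ has a chart $T$, and $\mathbf e$ is a basis of $V\otimes\hat{\mathcal O}$ over $U^{(\infty)}$ such that $\gamma_i\mathbf e=\mathbf eM_i$, where the $M_i$ are matrices over $\mathcal O(U)$ with $|M_i-1|\le|p|^2$. Then the matrix of $\Theta$ in the basis $\mathbf e$ is, up to a sign convention,
$$\sum_i\log(M_i)\,d\log T_i.\tag{2.1.1}$$
Such a basis exists étale locally.

The *rank* of $\Theta$ at a point is the dimension of the span of its matrix entries, which are covectors. It does not depend on the basis. By (2.1.1), on a connected space the rank equals its maximum $r$ off a nowhere dense Zariski closed subset.

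**2.2.** *The minors.* Let $X$, $\tilde X$ be as in the introduction, $T$ a chart of $X$, and $V$ the local system defined by $G\subset GL_N(\mathbb Z_p)$. Over $\tilde X$ our $V$ has a tautological basis, so $\Theta$ is a matrix with entries in $\Omega^1(X)\otimes_{\mathcal O(X)}B$.

Let $J$ be an $r$-tuple of matrix positions, and $I\subset\{1,\dots,d\}$ a subset with $d-r$ elements. Write $\Theta_J$ and $d\log T_I$ for the corresponding wedge products. The *minor* $\mu_{J,I}\in B$ is defined by
$$\Theta_J\wedge d\log T_I=\mu_{J,I}\,d\log T.$$
For $r=0$ the only minor is 1.

For a point $\tilde x$ of $\tilde X$ over $x\in X$ set $m_I(x):=\max_J|\mu_{J,I}(\tilde x)|$. Conjugation by $GL_N(\mathbb Z_p)$ preserves this maximum, so $m_I$ is a continuous function on the Berkovich space of $X$. The rank at $x$ equals $r$ if and only if some $m_I(x)$ is nonzero.

The Shilov boundary of $X$ is finite and meets no nowhere dense Zariski closed subset. Fix $\varepsilon>0$ such that $\max_Im_I>\varepsilon$ on it. We call a classical point $x$ *good* if $\max_Im_I(x)\ge\varepsilon$.

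*Remark.* The norm of a function on a finite étale covering of $X$ is its supremum over the points above good points. Indeed, the norm is attained above the Shilov boundary, and classical points are dense. By continuity, the same is true for the elements of $B_\infty:=\hat{\mathcal O}(\tilde X\times_XX^{(\infty)})$, and hence for those of $B=B_\infty^\Gamma$.

**2.3.** *Comparison with Kummer theory.* Let $V$ be a local system on $P$ with a trivialization modulo $p^m$. The bases of $V$ that lift the trivialization form a torsor $\tilde P$ under $1+p^m\mathrm{Mat}_N(\mathbb Z_p)$. Over $\tilde P$ we write $\Theta$ as a matrix in the tautological basis $\mathbf v$.

The homomorphism $g\mapsto(g-1)/p^m \bmod p^m$ yields a matrix $\chi$ of classes in $H^1(P,\mathbb Z/p^m)$. Since $\operatorname{Pic}P=0$, its entries are Kummer classes of units, which we normalize to equal 1 at the origin. Denote by $u$ the array of these units. The operations $\log$ and $d\log$ are applied to $u$ entry by entry.

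**Proposition.** *There are $m_0$ and $c_0$, depending only on $p,d,N$, such that for $m\ge m_0$ one has on $\tilde P$*
$$|p^{-m}\Theta-d\log u|\le c_0|p|^m.\tag{2.3.1}$$

We fix the sign in (2.1.1) so that (2.3.1) holds.

*Proof.* We write $O(\lambda)$ for a quantity whose norm is at most a constant times $|\lambda|$, or times $\lambda$ if $\lambda$ is a real number. We use the chart $T_i=1+pz_i$.

(a) By 1.1(a), $p$ times the given basis of $V/p^m$ lifts to sections of $V\otimes\hat{\mathcal O}^+$ over $P^{(\infty)}$. Dividing by $p$, we get a basis $\mathbf e=\mathbf vF$ over $P^{(\infty)}$ with $F=1+O(p^m)$. Then $\gamma_i\mathbf e=\mathbf eM_i$ with $M_i=1+O(p^m)$.

(b) We modify $\mathbf e$ by the usual iteration (cf. [F]) so that the $M_i$ have entries in $\mathcal O(P)$. Write $M_i=1+a_i+x_i$, where $a_i$ has entries in $\mathcal O(P)$ and $\tau(x_i)=0$. Put $\xi:=\max|x_i|$.

Project the relation $M_i\gamma_i(M_j)=M_j\gamma_j(M_i)$ to $\operatorname{Ker}\tau$. This gives
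$$(\gamma_i-1)x_j-(\gamma_j-1)x_i=O(|p|^m\xi).$$
By 1.1(c) there is $y=O(\xi)$ with $x_i-(\gamma_i-1)y=O(|p|^m\xi)$. Replace $\mathbf e$ by $\mathbf e(1-y)$. The $a_i$ change by $O(|p|^m\xi)$, and the new $\xi$ is $O(|p|^m\xi)$.

For large $m$ the process converges. In the limit $x_i=0$, and we still have $F,M_i=1+O(p^m)$. The $M_i$ now commute.

(c) Let $\sigma=(g,\gamma)$ be an element of the Galois group of $\tilde P\times_PP^{(\infty)}$, with $\sigma\mathbf v=\mathbf vg$. Then
$$g\,\sigma(F)=F\exp\Big(\sum\kappa_i(\gamma)\log M_i\Big),$$
and hence
$$\sigma(F)-F=\sum\kappa_i(\gamma)\log M_i-(g-1)+O(p^{2m}).$$
Multiply by $p^{s-m}$, where $s$ is a large integer independent of $m$. The left side becomes the coboundary of the integral matrix $p^{s-m}(F-1)$. So the integral class $p^{s-m}\sum\kappa_i\log M_i$ and $p^s$ times the Kummer class of $u$ agree in $H^1(P,\hat{\mathcal O}^+/p^m)$.

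By part (i) of the lemma in 1.3, the matrix $\theta$ of (2.1.1) equals $p^md\log u+O(p^{2m})$. Finally, $\Theta=F\theta F^{-1}=\theta+O(p^{2m})$. ∎

## 3. The Ax-Sen-Tate theorem.

**3.1.** *The splitting theorem.* From now on $c$ denotes constants that depend only on $X$, its chart, the tower, and $\varepsilon$. They are independent of $n$, of points, and of auxiliary coverings. The same convention applies to $O(\cdot)$.

A *box* at a classical point $x$ is an étale map $P\to X$ sending $0$ to $x$. Its *volume* is the norm of the pullback of $d\log T$. It has *level $n$* if the pullback of $V/p^n$ is trivial. In that case it lifts to $X_n$ through each point above $x$.

**Theorem.** *(a) There is an integer $a\ge3$ such that, for every classical $x$ and $n\ge m_0$, the formula $T_i=T_i(x)\exp(p^{n+a}z_i)$ defines a box of level $n$ at $x$.*

*(b) Let $\varepsilon>0$. For every classical $x$ and every $I$ with $m_I(x)\ge\varepsilon$, and for every $n$, there is a box of level $n$ at $x$ of volume $\ge c^{-1}|p|^{rn}$. It has coordinates $z_1,\dots,z_r$, $(w_i)_{i\in I}$ such that $T_i=T_i(x)\exp(\varpi w_i)$ for $i\in I$, where $\varpi\in C$ and $c^{-1}\le|\varpi|\le|p|^2$.*

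The proof occupies §4. In this section we deduce from it the theorem of the introduction.

**3.2. Proposition.** *Let $\mu=\mu_{J,I}$ be any minor, $n\ge m_0$, and $Y\to X_n$ a Galois covering. There is an $A_n$-linear map $t:\mathcal O(Y)\to A_n$ such that*
$$|t(1)-\mu|\le c|p|^n,\qquad |t(f)-t(1)f|\le c\,\delta(f).\tag{3.2.1}$$

*Proof.* (a) *The construction.* The homomorphism $g\mapsto(g-1)/p^n$ on $G_n$ gives a matrix $\chi$ of classes in $H^1(X_n,\mathbb Z/p^n)$. Consider the cup product
$$\alpha:=\chi_J\cup\kappa_I\in H^d(X_n,\mathbb Z/p^n).$$
By 1.1(a), the image of $p\alpha$ in $H^d(X_n,\hat{\mathcal O}^+/p^n)$ comes from $H^d(\Gamma,\cdot)$, that is, from the coinvariants. So it is the reduction of the class $[b]$ of some $b\in\mathcal O^+(X_n^{(k)})$.

Enlarging $k$, choose $e\in\mathcal O(Y^{(k)})$ as in 1.1(b), and set
$$t(f):=p^{rn-1}\,\tau\big(b\operatorname{Tr}(ef)\big).\tag{3.2.2}$$

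By the remark in 2.2, it suffices to check (3.2.1) over the boxes of 3.1(b) at good points, lifted to $X_n$ in all possible ways. Let $P\to X_n$ be such a lifting.

(b) *The first inequality.* Over $P$ the entries of $\chi$ are the Kummer classes of the units $u$ of 2.3. So $\alpha$ is the reduction of an integral class whose image under $\mathrm{ht}$ is $d\log u_J\wedge d\log T_I$. By (1.3.2) and part (i) of the lemma in 1.3,
$$\tau(b)\,d\log T=p\;d\log u_J\wedge d\log T_I+O(p^n).$$
Every factor of the wedge product has norm $\le1$. Hence (2.3.1) turns this into
$$\tau(b)\,d\log T=p^{1-rn}\mu\;d\log T+O(p^n).$$
Multiply by $p^{rn-1}$ and divide by $d\log T$, whose norm is $\ge c^{-1}|p|^{rn}$. We get $t(1)=\mu+O(p^n)$.

(c) *The second inequality.* Put $Y_P:=Y\times_{X_n}P$. Formula (3.2.2) defines an $\mathcal O(P)$-linear map $\mathcal O(Y_P)\to\mathcal O(P)$. By (1.3.1) and the bound on the volume, its norm is $\le c$.

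The lemma in 1.2, applied to the fixed affinoid $P$, gives $f_0\in\mathcal O(P)$ with $|f-f_0|\le c\,\delta(f)$ on $Y_P$. It remains to write
$$t(f)-t(1)f=t(f-f_0)-t(1)(f-f_0).\qquad∎$$

**3.3.** *Proof of (i) and (ii).* Let $f\in B$ and $\eta>0$. Since $B\subset B_\infty$, for all large $n,k$ there is $f'\in\mathcal O(X_n^{(k)})$ with $|f-f'|\le\eta$. As $f$ is $\Gamma$-invariant, one has $\delta(f')\le\eta$ for the covering $X_n^{(k)}\to X_n$. By (3.2.1),
$$|\mu f-t(f')|\le c\,(\eta+|p|^n|f|).$$
So $\mu f\in B_0$, which is (i).

Suppose now that the rank is constant. By (i), the minors $\mu_j$ lie in $B_0$. They have no common zero on its Berkovich spectrum, which is the limit of those of the $X_n$. So they generate the unit ideal of $B_0$, and (i) gives $B=B_0$.

By density there are $\nu_j\in A_{n_0}$, for some $n_0$, with $|\sum\nu_j\mu_j-1|<1$. Let $t_j$ be the maps of 3.2. For all $n$ beyond a bound independent of $Y$, the function $h:=\sum\nu_jt_j(1)\in A_n$ satisfies $|h-1|<1$. Then
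$$\rho:=h^{-1}\sum\nu_jt_j$$
is a retraction, and $|f-\rho(f)|\le c\,\delta(f)$ by (3.2.1). The finitely many remaining $n$ are covered by the lemma in 1.2. ∎

*Remarks.* (i) Since $\delta(f)\le|f|$, the retractions have uniformly bounded norm.

(ii) For large $n$ the element $b':=p^{-1}h^{-1}\sum\nu_jb_j$ of some $\mathcal O(X_n^{(k)})$ satisfies
$$|b'|\le c,\qquad p^{rn}\tau(b')=1.\tag{3.3.1}$$

**3.4.** *Proof of (iii).* We adapt the argument used for sousperfectoid rings in [HK]. Since $B=B_0$, the space $\operatorname{Spa}(B,B^\circ)$ is $\varprojlim|X_n|$. Each of its rational subsets is the preimage of a rational subdomain $U$ of some $X_m$. Put $A':=\mathcal O(U)$. The corresponding localization of $B$ is $B\hat\otimes_{A_m}A'$.

Fix $n\ge m$. The ring $B_\infty$ is the completed union of the rings $\mathcal O(X_{n'}^{(k)})$, $n'\ge n$, and each $X_{n'}^{(k)}$ is Galois over $X_n$. Tensor the retractions of (ii) with $A'$. We see that the tensor norm on $A_n\otimes_{A_m}A'$ is at most $c$ times the norm induced from $B_\infty\hat\otimes_{A_m}A'$, with $c$ independent of $n$. Therefore
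$$B\hat\otimes_{A_m}A'\to B_\infty\hat\otimes_{A_m}A'$$
is a closed topological embedding.

The target is a rational localization of a perfectoid ring, so it is uniform. Hence the source is uniform too. Thus $B$ is stably uniform, and so sheafy ([BV], [M]).

Being uniform, $B\hat\otimes_{A_m}A'$ is the completion of $\bigcup\mathcal O(U\times_{X_m}X_n)$ for the supremum norm. By (ii), applied to the connected components of $U$, this is $\hat{\mathcal O}(U\times_{X_m}\tilde X)$. ∎

**3.5.** *Proof of (iv).* Localizing on $X$ and renumbering, we can assume that $m_I\ge\varepsilon>0$ everywhere for $I=\{r+1,\dots,d\}$. We show that then $H^\cdot(\tilde X,\hat{\mathcal O})=H^\cdot(\Gamma,B_\infty)$ is the exterior algebra over $B$ on the $\kappa_i$, $i\in I$.

(a) *The case $r=d$.* Fix $k$, and take a large $n\ge k$ and $b'$ as in (3.3.1). Let $\tau_k$ be the average over $p^k\Gamma$, and put
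$$y_k:=p^{d(n-k)}\tau_k(b')\in\mathcal O(X_n^{(k)}).$$
Its trace over $\Gamma/p^k\Gamma$ is $p^{dn}\tau(b')=1$.

The boxes of 3.1(a) lift to $X_n^{(k)}$ through every classical point. On such a lifting $\tau_k=\tau_S$ for $S=T^{1/p^k}$, and $|d\log S|=|p|^{d(n+a-k)}$. So $|y_k|\le c$ by (1.3.1). Choose $s$ with $|p^sy_k|\le1$ for all $k$.

Set $M:=B_\infty^\circ/p^{s+1}$; this is a discrete $\Gamma$-module. Since $p^s$ is the trace of the integral element $p^sy_k$, it kills $H^i(\Gamma/p^k\Gamma,M^{p^k\Gamma})$ for $i>0$. So it kills the direct limit $H^i(\Gamma,M)$.

Thus every integral Koszul cocycle $x$ of positive degree can be written as $x=p^{-s}\partial y+px'$, where $y$ is an integral cochain and $x'$ an integral cocycle. Iterating, we get $H^{>0}(\Gamma,B_\infty)=0$.

(b) *The general case.* Write $\Gamma=\Gamma'\times\Gamma''$, where $\Gamma''$ corresponds to $I$. Let $\tilde X'$ be the $G\times\Gamma''$-torsor obtained from $\tilde X$ by adjoining the $p$-power roots of the $T_i$, $i\in I$. It corresponds to the sum of $V$ and the rank 2 unipotent local systems defined by the $\kappa_i$. The entries of its Sen operator include those of $\Theta$ and, up to sign, the $d\log T_i$, $i\in I$. So that operator has rank $d$ everywhere.

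By (a), $H^j(\Gamma',B_\infty)=H^j(\tilde X',\hat{\mathcal O})$ vanishes for $j>0$. Therefore
$$H^\cdot(\Gamma,B_\infty)=H^\cdot(\Gamma'',B'),\qquad B':=\hat{\mathcal O}(\tilde X').$$

By (ii), the finite sums $f=\sum f_\alpha T^\alpha$ are dense in $B'$; here $f_\alpha\in A_n$ for some $n$, and $\alpha\in(\mathbb Z[1/p]\cap[0,1))^I$. The coefficient $f_\alpha$ is the average of $fT^{-\alpha}$. On a box of 3.1(b) it can be computed as $\tau_S(fT^{-\alpha})$ for
$$S=(1+pz_1,\dots,1+pz_r,(T_i)_{i\in I}).$$
One has $|d\log S|=|p|^r|\varpi|^{d-r}\ge c^{-1}$. So (1.3.1) gives $|f_\alpha|\le c|f|$, uniformly in $n$ and $\alpha$.

Hence $B'$ is the completed direct sum of the $B_0T^\alpha=BT^\alpha$. For $\alpha\neq0$, some $\gamma_i-1$ acts on $BT^\alpha$ by a scalar of absolute value $\ge|p|^{1/(p-1)}$. So the Koszul complex of the completed sum of these terms is contractible. The term $\alpha=0$ gives the exterior algebra. ∎

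**3.6.** *A tower without density.* The next example is a variant of André's observation [A] that a ramified finite extension of a perfectoid algebra need not be perfectoid.

Let $\ell\ge2$ be prime to $p$, let $X$ be the curve $|s|\le1$, $|1+s^\ell|=1$, and put $q:=1+s^\ell$. The function $s-\zeta$, where $\zeta^\ell=-1$, is a chart. Let $\tilde X$ be the $\mathbb Z_p$-torsor of $p$-power roots of $q$. Its Sen operator is given by $d\log q$, which vanishes exactly at $s=0$.

**Proposition.** *For this tower $B_0\ne B$. So (0.1) does not hold over the $X_n$ with a constant independent of $n$.*

*Proof.* Put $R:=\mathcal O_C\langle q^{\pm1/p^\infty}\rangle$ and $R':=R[s]/(s^\ell-q+1)$. The reduction of the evident model of $X_n$ has equation $s^\ell=(q^{1/p^n}-1)^{p^n}$, so it is integral. Hence $B_0=R'[1/p]$. In particular, there is a continuous homomorphism $B_0\to C[\epsilon]/\epsilon^2$ with $q^{1/p^n}\mapsto1$ and $s\mapsto\epsilon$. It gives a nonzero bounded point derivation of $B_0$.

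The ring $R'$ is finite over the perfectoid ring $R$. By [BS] Theorem 10.11, there is an initial perfectoid $R'$-algebra $R'_{\rm perfd}$. Its generic fiber represents the diamond $\tilde X$, so $B=R'_{\rm perfd}[1/p]$ is perfectoid.

Every element of $B^\circ$ is then of the form $g^p+ph$ with $g,h\in B^\circ$. So a bounded point derivation $D$ of $B$ satisfies $\|D\|\le|p|\,\|D\|$, and it vanishes. Thus $B_0\neq B$.

A uniform inequality (0.1), applied to the elements $f'$ of 3.3, would give $B_0=B$. ∎

## 4. Proof of the splitting theorem.

**4.1.** We use two elementary facts about a polydisc.

(a) If $g\in\mathcal O(P)$ and $|\partial g/\partial z_i|\le\eta$, then every monomial of $g$ that involves $z_i$ has norm $\le\eta\lambda/(1-\lambda)$ on the region $|z_i|\le\lambda<1$. Indeed, if $z_i$ occurs with exponent $k$, then the coefficient has absolute value at most $\eta/|k|\le\eta k$, and $k\lambda^k\le\lambda/(1-\lambda)$. For $\lambda=|p|$ the bound is at most $\eta$.

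(b) In the setting of 2.3 one has $|u-1|<1$, so $\log u$ has entries in $\mathcal O(P)$. Suppose that $|\log u|\le|p|^3$ on a subpolydisc $Q$ containing $0$. Then $u=\exp(p^{-1}\log u)^p$ on $Q$. Hence $\chi$ vanishes modulo $p$ there, that is, $V/p^{m+1}$ is trivial on $Q$.

We enlarge $m_0$ so that $c_0|p|^{m_0}\le|p|^3$.

**4.2.** *Proof of (a).* The derivations $T_i\partial/\partial T_i$ are bounded operators on $A_{m_0}$. So there is $k_0$, independent of the point, such that the Taylor expansions of the elements of $A_{m_0}$ at any classical point converge for $|\log(T_i/T_i(x))|\le|p|^{k_0}$. Thus for $k\ge k_0$ the formula $T_i=T_i(x)\exp(p^kz_i)$ defines a box $P(x,k)$ of level $m_0$.

On $P(x,k)$ one has $\Theta=O(p^k)$. Choose $a\ge\max(3,k_0)$ such that $|\Theta|\le|p|^{m+3}$ on $P(x,m+a)$ for all $m$ and $x$.

Suppose $P(x,m+a)$ has level $m\ge m_0$. By (2.3.1), $|d\log u|\le|p|^3$ on it. By 4.1(a), $|\log u|\le|p|^3$ on $P(x,m+a+1)$. By 4.1(b), that box has level $m+1$. Part (a) follows by induction. ∎

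**4.3.** *The first thin box.* The argument of 4.2 shrinks all $d$ directions by $p$ at each step. For (b) we shrink only $r$ of them by $p$, and the others by factors whose product converges.

Fix $x$ and $I$ with $m_I(x)\ge\varepsilon$, and a point $\tilde x$ above $x$. On a box of level $m$ at $x$ we always use the trivialization of $V/p^m$ that agrees with $\tilde x$. Choose $J$ with $|\mu_{J,I}(\tilde x)|=m_I(x)$, and let $\vartheta$ be the column of the $r$ entries of $\Theta$ indexed by $J$.

Apply (2.3.1) on $P(x,l+a)$, $l\ge m_0$. It shows that the coefficients of $\Theta$ in the basis $d\log T_i$ agree up to $O(p^l)$ with analytic functions on that box of norm $\le|p|^{-a}$. So on the smaller box $P(x,2l+a)$ these coefficients differ from their values at $\tilde x$ by $O(p^l)$. For $l$ large, independently of $x$, the minor $\mu_{J,I}$ therefore remains nonzero and maximal in absolute value among the $\mu_{J',I}$. The rank is at most $r$ everywhere, so Cramer's rule gives:

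$(*)$ *At every point of this box, each entry of $\Theta$ is a linear combination of the entries of $\vartheta$ with coefficients of absolute value $\le1$.*

Put $y_i:=\log(T_i/T_i(x))$. The linear map $y\mapsto(\vartheta(\tilde x)y,\,y_I)$ has bounded entries, and its determinant has absolute value $\ge\varepsilon$. So its inverse is bounded. Hence there is an integer $a'\ge a$, independent of $x$ and $l$, such that the unit polydisc in the coordinates
$$z:=p^{-2l-a'}\vartheta(\tilde x)y,\qquad w:=p^{-2l-a'}y_I$$
lies in $P(x,2l+a)$. It is a box of level $2l$, and on it $p^{-2l-a'}\vartheta=dz+O(p^l)$.

We fix $m_1=2l$ so large that $(*)$ holds, that this last error has norm $\le|p|^4$, and that $c_0|p|^{m_1-a'-1}\le|p|^4$. We obtain a box $P_{m_1}$ of volume $\ge c^{-1}$.

**4.4.** *The induction.* Put $\eta_{m_1}:=|p|^4$, and $\eta_{m+1}:=c_0|p|^{m-a'-1}$ for $m\ge m_1$. Then
$$c_0|p|^{m-a'}\le\eta_m\le|p|^4.$$
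We construct nested boxes $P_m$ at $x$, of level $m\ge m_1$, with coordinates $(z,w)$ such that $w$ is a constant multiple of $y_I$ and
$$|p^{-m-a'}\vartheta-dz|\le\eta_m.\tag{4.4.1}$$

Suppose we have $P_m$, and let $u$ be its array of units. By $(*)$ and (4.4.1), the form $p^{-m}\Theta$ has norm $\le|p|^{a'}$, and its $dw$-components have norm $\le|p|^{a'}\eta_m$. By (2.3.1), the same bounds hold for $d\log u$.

Choose $\pi_m\in C$ with $\eta_m^{1/2}\le1-|\pi_m|\le2\eta_m^{1/2}$, and set
$$Q:=\{|z|\le|p|,\ |w|\le|\pi_m|\}\subset P_m.$$
By 4.1(a), the monomials of $\log u$ that involve $z$ have norm $\le|p|^{a'}$ on $Q$. The remaining ones have norm $\le|p|^{a'}\eta_m^{1/2}$. So $Q$ has level $m+1$ by 4.1(b).

Rescaling $z$ alone would worsen (4.4.1), so we take new coordinates from the units themselves. Let $g:=p^{-a'}(\log u_j)_{j\in J}$. By (2.3.1),
$$|dg-p^{-m-a'}\vartheta|\le c_0|p|^{m-a'}.\tag{4.4.2}$$
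Hence $|dg-dz|\le\eta_m$. Since $g(0)=0$, 4.1(a) gives $|g-z|\le\eta_m^{1/2}<|p|$ on $Q$. Therefore
$$z':=g/p,\qquad w':=w/\pi_m$$
identify $Q$ with the unit polydisc. This is the box $P_{m+1}$.

Passing from $P_m$ to $P_{m+1}$ does not increase the norm of a form. So (4.4.2), divided by $p$, gives $|p^{-m-1-a'}\vartheta-dz'|\le\eta_{m+1}$, which is (4.4.1) for $m+1$.

The step multiplies the volume by $|p|^r|\pi_m|^{d-r}$, and it multiplies the constant $\varpi$ in $y_I=\varpi w$ by $\pi_m$. One has $|\pi_m|\ge1-2\eta_m^{1/2}\ge 1/2$ and $\sum\eta_m^{1/2}<\infty$. So $\prod|\pi_m|$ is bounded below by a positive constant independent of $x$.

Thus for $n\ge m_1$ the box $P_n$ has volume $\ge c^{-1}|p|^{rn}$, and $c^{-1}\le|\varpi|\le|p|^2$. For $n<m_1$ we use $P_{m_1}$. This proves (b). ∎
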